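\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Auger decay of heavy atoms]{Proof of Wentzel's Law\\ for the Auger Decay of Heavy Atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

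\begin{abstract}
  We remove an electron from the innermost shell of a neutral atom of
  atomic number $Z$ and let the remaining electrons evolve under the
  many-body Schr\"odinger equation with Coulomb interaction. We prove
  that, as $Z\to\infty$, the probability that the vacancy is still
  present at time $\tau$ converges to $e^{-\Gamma\tau}$. Here $\tau$ is
  measured in atomic units, and $\Gamma>0$ is given by Wentzel's golden
  rule for the Bohr atom with infinitely many electrons. We also obtain
  the energies and intensities of the lines in the spectrum of the
  emitted electron. Thus the repulsion between the core electrons, which
  the strong Scott conjecture discards, produces an irreversible law on
  a time scale $Z$ times longer than that of Thomas--Fermi theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some results on the core of a heavy atom}

In atomic units and with two spin states, the ground state energy of a
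neutral Schr\"odinger atom satisfies
\begin{equation}\label{eq:scott}
  E(Z)=E^{\rm TF}(1)\,Z^{7/3}+\tfrac12Z^2+o(Z^2).
\end{equation}
The Thomas--Fermi term was established by Lieb and Simon \cite{LS}. The
second term was predicted by Scott \cite{Scott} and proved by Hughes
\cite{Hughes} and by Siedentop and Weikard \cite{SW}; see also
\cite{IS,SS}. It comes from the core, that is, from the electrons at
distance $1/Z$ from the nucleus. Lieb's strong Scott conjecture
\cite{Lieb} identifies the density of the core with that of the Bohr
atom, in which all hydrogenic orbitals are occupied. It was proved by
Iantchenko, Lieb and Siedentop \cite{ILS}, for Chandrasekhar atoms by
Frank, Merz, Siedentop and Simon \cite{FMSS}, and in the Furry picture by
Merz and Siedentop \cite{MS}. We refer to \cite{FM,Ivrii} for quantitative
results and to \cite{FMS} for a review.

As emphasized in \cite{FMSS}, these theorems show that the core electrons
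of a ground state behave as if they did not interact. This is no longer
so when the core is excited. If an electron is removed from the lowest
shell, the K-shell, then two other electrons can collide in such a way
that one of them fills the vacancy and the other one leaves the atom. This
process was discovered by Meitner \cite{Meitner} and Auger \cite{Auger}.
In 1927 Wentzel \cite{Wentzel} computed its rate by what is now called the
golden rule and found that, for hydrogenic orbitals, the rate does not
depend on $Z$. His formula is the basis of the theory of inner shell
widths and of Auger spectroscopy \cite{Bambynek}.

For a \emph{fixed} number of electrons and $Z\to\infty$ the repulsion is a
small perturbation. In this regime the golden rule was justified by Simon
\cite{Simon}, and exponential decay laws follow from the work of Hunziker
\cite{Hunziker}; see also \cite{SofferWeinstein}. Related results concern
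small systems coupled to free reservoirs \cite{BFS,Davies} and equilibrium
correlations of a weakly nonlinear lattice model \cite{LukkarinenSpohn}.
None of them applies to an atom with about $Z$ electrons. There the total
repulsion, of order $Z^{7/3}$, is much larger than the energy $Z^2$ of the
transition, and no unperturbed eigenvector is available from which to
start. Mean-field descriptions of the dynamics (see, e.g., \cite{PRSS})
concern the Thomas--Fermi time $1/Z$, during which the vacancy does not
decay.

In this paper we derive Wentzel's law for heavy atoms from the
many-body Schr\"odinger equation. To our knowledge, this is the first
proof of an exponential decay law for a Coulomb system whose number of
electrons tends to infinity.

\subsection{Definitions and main results}

Let $\gh=L^2(\R^3:\mathbb C^2)$ and $p=-\ri\nabla$. If lengths are
measured in units of $1/Z$, the Hamiltonian of $N$ electrons and a nucleus
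of charge $Z\in\mathbb N$ is $Z^2H$, where
\begin{equation*}
  H=H_0+\lambda W,\qquad H_0=\sum_{i=1}^Nh_i,\qquad W=\sum_{i<j}w_{ij}
  \qquad\text{in}\ \bigwedge\nolimits^N\gh
\end{equation*}
and
$$
\lambda=1/Z,\qquad h=\tfrac12p^2-|x|^{-1},\qquad w_{ij}=|x_i-x_j|^{-1}.
$$
We always assume that $N\le Z$. Then the excitation energy
$$
\cK:=H-Z^{-2}E(Z)
$$
is a non-negative operator.

The lowest eigenvalue of $h$ is $-1/2$. We denote the corresponding
projection by $P$, put $Q=1-P$, and let $\varphi_s$,
$s\in\{\uparrow,\downarrow\}$, be the usual basis of $\ran P$. The other
eigenfunctions of $h$, chosen orthonormal and enumerated in some order,
carry Greek indices: $h\varphi_\alpha=e_\alpha\varphi_\alpha$ with
$-1/8\le e_\alpha<0$. We write $a(g)$ for the annihilation operator of
$g\in\gh$ and abbreviate $a_s=a(\varphi_s)$, $a_\alpha=a(\varphi_\alpha)$.
The number of vacancies in the K-shell is
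$$
\cV:=a_\uparrow a_\uparrow^*+a_\downarrow a_\downarrow^*=2-\sum_{i=1}^NP_i .
$$
A sequence of normalized vectors $\Psi_Z\in\bigwedge^{N(Z)}\gh$ in the
form domain of $H$ is called a \emph{vacancy sequence} if
\begin{equation}\label{eq:vacancy}
  \lim_{Z\to\infty}\|(\cV-1)\Psi_Z\|=0\qquad\text{and}\qquad
  \limsup_{Z\to\infty}\,(\Psi_Z,\cK\Psi_Z)\le\tfrac12 .
\end{equation}
The main example is the state produced by sudden ionization,
\begin{equation}\label{eq:sudden}
  \Psi_Z=a_s\Psi_Z^0/\|a_s\Psi_Z^0\| ,
\end{equation}
where $\Psi_Z^0$ is any normalized ground state of the neutral atom; see
Proposition \ref{redux}.

If the electrons in the orbitals $\alpha$ and $\beta$ take part in the
transition, the emitted electron has the energy
$E_{\alpha\beta}:=e_\alpha+e_\beta+\frac12\in[\frac14,\frac12)$. Let
\begin{equation*}
  F_{s\alpha\beta}:=\left(|\cdot|^{-1}*(\overline{\varphi_s}\cdot\varphi_\beta)\right)\varphi_\alpha
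  -\left(|\cdot|^{-1}*(\overline{\varphi_s}\cdot\varphi_\alpha)\right)\varphi_\beta .
\end{equation*}
Wentzel's rates for the Bohr atom are
\begin{equation}\label{eq:gamma}
  \Gamma_{\alpha\beta}:=2\im\left(F_{\uparrow\alpha\beta},(h-E_{\alpha\beta}-\ri0)^{-1}F_{\uparrow\alpha\beta}\right),
  \qquad \Gamma:=\sum_{\alpha<\beta}\Gamma_{\alpha\beta} .
\end{equation}
We show in Appendix \ref{a:gamma} that $0<\Gamma<\infty$. Our results are
as follows.

\begin{Thm}[Exponential decay of the vacancy]\label{decay}
  Let $\Psi_Z$ be a vacancy sequence, for instance \eqref{eq:sudden}, and
  let $\Psi_Z(\tau)=e^{-\ri\tau Z^2H}\Psi_Z$. Then for every $\tau\ge0$,
  $$
  \lim_{Z\to\infty}\left(\Psi_Z(\tau),\cV\,\Psi_Z(\tau)\right)=e^{-\Gamma\tau}.
  $$
\end{Thm}

\begin{Thm}[The Auger spectrum]\label{spectrum}
  Under the same assumptions, for every $\tau\geq 0$ and every
  $f\in C_{\rm c}^\infty((\frac15,3))$,
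  $$
  \lim_{Z\to\infty}\Big(\Psi_Z(\tau),\sum_{i=1}^Nf(h_i)\,\Psi_Z(\tau)\Big)
  =\left(1-e^{-\Gamma\tau}\right)\sum_{\alpha<\beta}\frac{\Gamma_{\alpha\beta}}{\Gamma}\,f(E_{\alpha\beta}).
  $$
\end{Thm}

The interaction is not regularized, and nothing is assumed about
correlations in the initial state. The energy condition in
\eqref{eq:vacancy} leaves room for arbitrary further excitations of energy
$o(Z^2)$, like the condition on approximate ground states in \cite{FMSS}.
The class \eqref{eq:vacancy} is invariant under complex conjugation, so
for negative times the limit in Theorem \ref{decay} is
$e^{-\Gamma|\tau|}$.

The two vacancies left behind by the transition can decay in turn. We do
not describe this cascade, whose electrons are slower than those counted
in Theorem \ref{spectrum}, but we have to show that it does not affect the
K-shell. Neither relativistic corrections nor the competing radiative
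decay are included in our model, and we do not estimate the speed of
convergence.

\subsection{Strategy of the proof}

The theorems are consequences of four propositions. The first one allows
us to work with states of sharply defined energy. Let
$\cN_\epsilon:=\sum_i\one(h_i\ge\epsilon)$.

\begin{Prop}\label{redux}
  The vectors \eqref{eq:sudden} form a vacancy sequence. For every
  $\epsilon>0$ and large $Z$ one has $\cN_\epsilon\le C_\epsilon(\cK+1)$.
  For every vacancy sequence $\Psi_Z$ there are a vacancy sequence
  $\Psi_Z'$ and numbers $\eta_Z\to0$ such that
  $\|(\cK+1)^{1/2}(\Psi_Z-\Psi_Z')\|\to0$ and
  \begin{equation}\label{eq:sharp}
    \Psi_Z'\in\ran\one(|\cK-\tfrac12|\le\eta_Z),\qquad
    (\Psi_Z',\cN_\epsilon\Psi_Z')\to0\quad\text{for all}\ \epsilon>0.
  \end{equation}
\end{Prop}

In the other three propositions, and in Sections \ref{s:fast} and
\ref{s:golden}, we fix $\tau>0$ and a vacancy sequence satisfying
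\eqref{eq:sharp}, and we write
$$
\Psi=\Psi_t=e^{-\ri tH}\Psi_Z',\qquad T=\tau\lambda^{-2},\qquad
\Av g=T^{-1}\int_0^Tg(t)\dt .
$$

Fix a smooth non-increasing function $\sigma^1$ which equals $1$ on
$(-\infty,1]$ and $0$ on $[2,\infty)$. For $0<\epsilon\le1/10$ we separate
slow, fast and very fast electrons by
$$
\sigma^\epsilon:=\sigma^1(\cdot/\epsilon),\qquad
\chi^\epsilon:=1-\sigma^\epsilon-\upsilon,\qquad \upsilon:=1-\sigma^1(\cdot-2).
$$
A function with a particle index stands for that function of $h$, for
instance $\upsilon_i=\upsilon(h_i)$. With $\jb x=(1+|x|^2)^{1/2}$ and
$\kappa_{ij}:=\jb{x_i-x_j}^{-1}$ we define
$$
\cI_\epsilon[\psi]:=\sum_{i\ne j}\|\kappa_{ij}(1-\sigma_i^\epsilon)\psi\|^2,\qquad
I_\epsilon:=\lambda\int_0^T\cI_\epsilon[\Psi_t]\dt .
$$
Since $\lambda\kappa_{ij}^2$ is the size of the force between two
electrons, $I_\epsilon$ measures the total impulse that the fast electrons
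receive during the whole life of the vacancy.

\begin{Prop}\label{impulse}
  For all $0<\epsilon\le1/10$ and $\delta>0$ one has
  $I_\epsilon=O(\lambda^{1/24-\delta})$.
\end{Prop}

This is the central estimate of the paper. It is used to prove the
following two rate equations.

\begin{Prop}\label{rate1}
  $(\Psi_T,\cV\Psi_T)=1-\Gamma\tau\Av(\Psi,\cV\Psi)+o(1)$.
\end{Prop}

\begin{Prop}\label{rate2}
  For real $f\in C_{\rm c}^\infty((\frac15,3))$,
  $$
  \sum_i\|f(h_i)\Psi_T\|^2=\tau\Av(\Psi,\cV\Psi)\sum_{\alpha<\beta}\Gamma_{\alpha\beta}f(E_{\alpha\beta})^2+o(1).
  $$
\end{Prop}

\begin{proof}[Proof of Theorem \ref{decay}]
  Since $\cV$ is bounded, we may assume \eqref{eq:sharp}. By Proposition
  \ref{rate1} the function $v_Z(\tau)=(\Psi_Z(\tau),\cV\Psi_Z(\tau))$
  satisfies $v_Z(\tau)=1-\Gamma\int_0^\tau v_Z+r_Z(\tau)$, where $r_Z\to0$
  pointwise. As $0\le v_Z\le2$, the $r_Z$ are locally uniformly bounded.
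  Hence
  $$
  v_Z(\tau)-e^{-\Gamma\tau}=r_Z(\tau)-\Gamma\int_0^\tau e^{-\Gamma(\tau-\tau')}r_Z(\tau')\,\mathrm d\tau'\to0
  $$
  by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
  By polarization it suffices to consider the square of a real function
  $f$. Since $\sum_if(h_i)^2\le C(\cK+1)$, Proposition \ref{redux} again
  allows us to assume \eqref{eq:sharp}. By Theorem \ref{decay},
  $\tau\Av(\Psi,\cV\Psi)\to(1-e^{-\Gamma\tau})/\Gamma$, and the claim
  follows from Proposition \ref{rate2}.
\end{proof}

We briefly explain the ideas behind the propositions. A vacancy in the
K-shell uses up all the available energy to order $Z^2$. Therefore, as
long as it is present, the Scott correction forces every other hydrogenic
orbital to be occupied. This replaces the factorization of correlations
which usually has to be propagated in the derivation of a kinetic
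equation.

What energy conservation does not provide is the sign in $-\ri0$. We must
show that the other electrons do not reflect the Auger electron back into
the core. The force on it can be of order $\lambda$ and acts for a time
$\lambda^{-2}$, so Duhamel's formula is useless. Instead we count
encounters. A fast electron passes a slow one only once and then receives
an impulse of order $\lambda$. By screening, there are much fewer than
$1/\lambda$ electrons outside the atom. We implement this with interaction
Morawetz inequalities, a device from the theory of nonlinear Schr\"odinger
equations \cite{CKSTT,PV}, and with propagation observables as in
scattering theory \cite{SigalSoffer}. Two obstacles arise. First,
collisions of slow electrons constantly create virtual fast ones; we remove
these by a normal form transformation. Second, the count is valid only if
the velocities change little, which is what we want to prove. We break
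this circle by bounding $I_\epsilon$ by a small multiple of
$1+I_{\epsilon/100}$ and iterating finitely many times.

Section \ref{s:local} contains some operator estimates. In Section
\ref{s:apriori} we derive a priori bounds and Proposition \ref{redux}.
Proposition \ref{impulse} is proved in Section \ref{s:fast}, and
Propositions \ref{rate1} and \ref{rate2} in Section \ref{s:golden}.

Throughout, $Z$ is large, and $A\lesssim B$ means $A\le CB$ with $C$
independent of $Z$, $N$, $t$ and the particle indices. We write $A\prec B$
if $A\lesssim\lambda^{-\delta}B+\lambda^{1/\delta}$ for every $\delta>0$.
For a two-particle operator $X$ we put $X_i=\sum_{l\ne i}X_{il}$. For a
$k$-particle operator, $\widehat X$ is the sum of $X_{i_1\dots i_k}$ over
all $k$-tuples of distinct indices. The operator $H$ is also considered on
$\gh^{\otimes N}$.

%%%%%%%%%%%%%%%%%%%%%%

\section{Quasi-local operators}\label{s:local}

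A \emph{weight} is a positive function $m$ on $\R^{3k}$ with
$m(\mathbf x)\le C\jb{\mathbf x-\mathbf x'}^Cm(\mathbf x')$. Sums and
suprema of any number of weights with the same $C$ are weights with this
$C$. Let $\one_z$ be the characteristic function of the unit cube with
center $z\in\mathbb Z^{3k}$. For an operator $X$ in $\gh^{\otimes k}$ we
write $X\in\cO(m)$ if
$$
\|\one_zX\one_{z'}\|\le C_n\,m(z)\jb{z-z'}^{-n}\qquad\text{for all}\ n,z,z'.
$$
We call $X$ \emph{regular} if also $p_jX,Xp_j\in\cO(m)$ for $1\le j\le k$.
For families of operators and weights all constants are understood to be
uniform. Clearly $\cO(m)^*=\cO(m)$ and $\cO(m)\cO(m')\subset\cO(mm')$.

The next lemma will be used constantly and mostly without mention.

\begin{Lem}\label{schur}
  Let $X_\nu\in\cO(m_\nu)$ be finitely many operators, each acting on at
  most $k$ of the $N$ particles. Let $m=\sum_\nu m_\nu$, and let $m'$ be a
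  weight on $\R^{3N}$. Then, with constants independent of $N$ and of the
  number of terms,
  $$
  \Big\|m'\sum_\nu X_\nu\psi_\nu\Big\|^2\lesssim\sum_\nu\|m'\sqrt{mm_\nu}\,\psi_\nu\|^2,
  \qquad
  \Big\|m'\sum_\nu X_\nu\psi\Big\|\lesssim\|m'm\psi\|.
  $$
\end{Lem}

\begin{proof}
  For a single operator this is Schur's test, applied for fixed values of
  the other variables. It follows that
  $|(\phi,m'X_\nu\psi_\nu)|\lesssim\|\sqrt{m_\nu/m}\,\phi\|\,\|m'\sqrt{mm_\nu}\,\psi_\nu\|$.
  Now sum over $\nu$ and use the Schwarz inequality.
\end{proof}

\begin{Lem}\label{calculus}
  {\rm(a)} Let $X\in\cO(m)$. If $g$ is a function with $|\nabla g|\le m'$,
  then $[g,X]\in\cO(mm')$. If $X$ is regular, then, whether or not $X$
  acts on particle $l\neq 1$,
  \begin{align*}
    |x_1|^{-1}X&\in\cO(m\jb{x_1}^{-1}), & [|x_1|^{-1},X]&\in\cO(m\jb{x_1}^{-2}),\\
    w_{1l}X&\in\cO(m\kappa_{1l}), & [w_{1l},X]&\in\cO(m\kappa_{1l}^2).
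  \end{align*}
  {\rm(b)} If $f$ is a Schwartz function, then $f(h)\in\cO(1)$ is regular,
  with constants bounded by Schwartz seminorms of $f$, and
  $f(h)-f(p^2/2)\in\cO(\jb x^{-1})$. Moreover, $e^{-\theta h}$ and
  $\sqrt\theta\,pe^{-\theta h}$ belong to $\cO(1)$, uniformly in
  $0<\theta\le1$.
\end{Lem}

\begin{proof}
  (a) For the first claim replace $g$ by $g-g(z)$ in
  $\one_z[g,X]\one_{z'}$. For the others write the Coulomb potential as a
  compactly supported part, which is controlled by Hardy's inequality in
  $x_1$, plus a smooth part of size $\jb x^{-1}$ with gradient of size
  $\jb x^{-2}$.

  (b) By the Combes--Thomas estimate, $(h-\zeta)^{-1}$ and
  $(p^2/2-\zeta)^{-1}$ are regular in $\cO(1)$ with constants polynomial
  in $\jb\zeta$ and $|\im\zeta|^{-1}$. The Helffer--Sj\"ostrand formula,
  the resolvent identity and (a) give the first two claims. The last one
  holds because the operators $e^{v\cdot x}he^{-v\cdot x}$, $|v|=1$, are
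  uniformly sectorial with form domain $H^1$.
\end{proof}

Since $h$ is bounded below, (b) applies to $\sigma^\epsilon$,
$\chi^\epsilon$ and $1-\upsilon$. The projection onto finitely many
eigenfunctions of $h$ is regular in $\cO(\jb x^{-n})$ for every $n$.

We call a two-particle operator $X$ \emph{non-resonant} if it is a finite
sum of operators $X'$ for which $X'$ or $X'^*$ is of the form
$$
\one(h_1\ge a_1)\one(h_2\ge a_2)\,X''\,\one(h_1\le b_1)\one(h_2\le b_2)
\qquad\text{with}\quad a_1+a_2>b_1+b_2 .
$$
When we write $X\in\cO(m)$ for such an operator, we mean that each summand
is in $\cO(m)$.

\begin{Lem}\label{homological}
  If $X\in\cO(m)$ is non-resonant, there is a regular $G\in\cO(m)$ with
  range in $H^2(\R^6)$ such that $[h_1+h_2,G]=X$. If $E$ and $E'$ are
  joint spectral projections of $h_1,h_2$ which annihilate the summands,
  $EX'E'=0$, then $EGE'=0$.
\end{Lem}

\begin{proof}
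  By linearity and taking adjoints we may assume that $X$ has the
  displayed form. Put
  $G=\int_0^\infty e^{-\theta(h_1+h_2)}Xe^{\theta(h_1+h_2)}\,\mathrm d\theta$
  and $5\eta=a_1+a_2-b_1-b_2$. Choose smooth $f_j$ equal to $1$ on
  $[a_j,\infty)$ and to $0$ below $a_j-\eta$, and $g_j\in C_{\rm c}^\infty$
  equal to $1$ on $[-1,b_j]$ and to $0$ above $b_j+\eta$. The integrand is
  $e^{-\eta\theta}X$, multiplied from the left by
  $e^{-\theta(h_j-a_j+\eta)}f_j(h_j)$ and from the right by
  $e^{\theta(h_j-b_j-\eta)}g_j(h_j)$, $j=1,2$. By Lemma \ref{calculus}(b)
  these factors are in $\cO(1)$ with constants polynomial in $\theta$, and
  an extra $p$ costs at most a factor $1+\theta^{-1/2}$. So the integral
  converges to a regular element of $\cO(m)$. The other claims follow from
  the formula for $G$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%

\section{A priori bounds}\label{s:apriori}

\subsection{Stability of the Scott correction}

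We measure the local concentration of electrons by the weights
$$
\cF_y:=\sum_i\jb{x_i-y}^{-7/4},\qquad \cF:=\sup_{y\in\R^3}\cF_y,\qquad
\cF_\sharp:=\sup_{y\in\R^3}\jb y^{-1/10}\cF_y ,
$$
and we put $\Phi_i:=\sum_{l\ne i}\kappa_{il}^2$. Note that $\cF\ge1$,
$\cF_0\le\cF_\sharp\le\cF$ and $\Phi_i\le\cF_{x_i}$. By Lemmas \ref{schur}
and \ref{calculus}, for a regular $X\in\cO(m)$,
\begin{equation}\label{eq:commW}
  \|m'[W,X]\psi\|\lesssim\|m'm\cF\psi\|.
\end{equation}
Next, let $r_0:=\lambda^{-5/6}$, which is much larger than the
Thomas--Fermi radius $\lambda^{-2/3}$. With
$\vartheta(x)=1-\sigma^1(2|x|/r_0)$, the function
$\cM:=\sum_i\vartheta(x_i)$ bounds the number of electrons in
$\{|x|\ge r_0\}$. Finally, let $\Pi=\one(h<0)$.

\begin{Lem}\label{stability}
  For fixed $\alpha$ and $\epsilon>0$ one has on $\bigwedge^N\gh$,
  uniformly in $N\le Z$ and $y\in\R^3$,
  \begin{gather}
    \cK\ge\tfrac12\cV+|e_\alpha|\,a_\alpha a_\alpha^*+\tfrac\epsilon4\,\cN_\epsilon-o(1),\label{eq:stab1}\\
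    \cF_y+\lambda^{11/12}\cM+\lambda^{1/3}\sum_ip_i^2\lesssim\cK+1.\label{eq:stab2}
  \end{gather}
  Moreover, $\Tr\jb x^{-2}\Pi<\infty$.
\end{Lem}

\begin{proof}
  \emph{Step 1.} We repeat the usual lower bound on the energy and keep the
  positive terms. Let $\rho^{\rm TF}$ be the neutral Thomas--Fermi density
  in our units, $\phi=|x|^{-1}-\lambda\rho^{\rm TF}*|x|^{-1}$, and
  $D[\rho]=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}$. By scaling and the
  Sommerfeld bound \cite{LS},
  $$
  0\le|x|^{-1}-\phi\lesssim\lambda^{2/3},\qquad
  \int\rho^{\rm TF}=Z,\qquad\int_{|x|\ge r}\rho^{\rm TF}\lesssim(\lambda r)^{-3}.
  $$
  Put $\tilde h=\frac12(1-\lambda^{2/3})p^2-\phi$. Solovej and Spitzer
  \cite{SS} (see also \cite{IS}) proved that the Thomas--Fermi potential
  $V$ of a neutral atom with unit nuclear charge satisfies, in $L^2(\R^3)$,
  $$
  \Tr(-\hbar^2\Delta-V)_-=\frac1{15\pi^2\hbar^3}\int V^{5/2}-\frac1{8\hbar^2}+o(\hbar^{-2})
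  \qquad\text{as}\ \hbar\to0 .
  $$
  We use this with $\hbar^2=\frac12(1-\lambda^{2/3})\lambda^{2/3}$ and
  compare with \eqref{eq:scott}. This gives
  $Z^{-2}E(Z)=-\Tr\tilde h_--\lambda D[\rho^{\rm TF}]+o(1)$.

  Let $\psi\in\bigwedge^N\gh$ be normalized, with one-particle density
  matrix $\gamma$ and density $\rho$. The Lieb--Oxford inequality states
  that $(\psi,W\psi)\ge D[\rho]-C\int\rho^{4/3}$, and the Lieb--Thirring
  inequality that $\int\rho^{5/3}\lesssim\Tr p^2\gamma$; see
  \cite{LiebSeiringer}. Therefore
  $C\lambda\int\rho^{4/3}\le\frac12\lambda^{2/3}\Tr p^2\gamma+O(\lambda^{1/3})$
  and
  \begin{equation}\label{eq:stab}
    \Tr\tilde h_+\gamma+\Tr\tilde h_-(1-\gamma)+\lambda D[\rho-\rho^{\rm TF}]\le(\psi,\cK\psi)+o(1).
  \end{equation}

  \emph{Step 2.} The resolvents of $h$ and $\tilde h$ differ by
  $O(\lambda^{2/3})$ in norm. Hence any fixed number of eigenvalues and
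  eigenprojections converge, and the second term in \eqref{eq:stab} is at
  least $(\psi,(\frac12\cV+|e_\alpha|a_\alpha a_\alpha^*)\psi)-o(1)$. Also
  $\|\one(h\ge\epsilon)\one(\tilde h\le\epsilon/2)\|\lesssim\lambda^{2/3}$,
  so that $\one(h\ge\epsilon)\le4\epsilon^{-1}\tilde h_++O(\lambda^{4/3})$.
  Since $N\le\lambda^{-1}$, this proves \eqref{eq:stab1}.

  \emph{Step 3.} Filling the hydrogen levels shows that
  $\Tr(\frac18p^2-|x|^{-1})\gamma'\ge-C(\Tr\gamma')^{1/3}$ for
  $0\le\gamma'\le1$. Since $E(Z)\le0$, this gives the bound on the kinetic
  energy. Next,
  $$
  \int\vartheta\rho\le\int\vartheta\rho^{\rm TF}+\Big|\int(1-\vartheta)(\rho-\rho^{\rm TF})\Big|
  \lesssim\lambda^{-1/2}+\sqrt{r_0D[\rho-\rho^{\rm TF}]} ,
  $$
  which gives the bound on $\cM$.

  For $b\ge1$ let $\gamma_b=\one(\tilde h\le1/b)$,
  $n_y=\Tr\one_{B(y,b)}\gamma_b$ and $n=\sup_yn_y$. The supremum is finite
  since $\gamma_b\lesssim(1+p^2)^{-2}$. Let $\theta$ be a cutoff function
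  which equals $1$ on $B(y,b)$, is supported in $B(y,2b)$ and satisfies
  $|\nabla\theta|\lesssim1/b$. The IMS formula gives
  $\Tr\tilde h\theta\gamma_b\theta\lesssim n/b$. By the Lieb--Thirring
  inequality and the bound at the beginning of this step, the same trace
  is at least $cn_y^{5/3}b^{-2}-Cn^{1/3}$. Thus $n\lesssim b^{3/2}$, and
  $$
  \Tr\one_{B(y,b)}\gamma\le2n+2\Tr(1-\gamma_b)\gamma\lesssim b^{3/2}+b\Tr\tilde h_+\gamma .
  $$
  Multiplying by $b^{-7/4}$ and summing over dyadic $b$ we obtain the bound
  on $\cF_y$. The estimate $n\lesssim b^{3/2}$ holds equally for $h$, which
  gives the last claim.
\end{proof}

\subsection{Higher moments}

In this subsection $\Psi$ is any normalized antisymmetric vector in
$\ran\one(\cK\le1)$. We use the following Agmon-type principle: if
$A\ge0$ is bounded and
\begin{equation}\label{eq:agmon}
  \re(A\Psi,\cK\Psi)\ge2(\Psi,A\Psi)-b\quad\text{for all such}\ \Psi,
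  \qquad\text{then}\quad(\Psi,A\Psi)\le b .
\end{equation}
Indeed, for $b\geq0$ the function
$g(\theta)=(e^{\theta\cK}\Psi,Ae^{\theta\cK}\Psi)$ satisfies
$g'\ge4g-2be^{2\theta}$ and $g=O(e^{2\theta})$, and it suffices to
integrate $(e^{-4\theta}g)'$ over $(0,\infty)$.

\begin{Lem}\label{moments}
  For all $k$ and $\epsilon>0$,
  $$
  \|\cF_\sharp^k\Psi\|+\|(\lambda^{11/12}\cM)^k\Psi\|\lesssim1,\qquad
  \|\cF^k\Psi\|+\|\cN_\epsilon^k\Psi\|\prec1 .
  $$
\end{Lem}

\begin{proof}
  Let $g>0$ be a bounded symmetric function on $\R^{3N}$ with
  $|\nabla g|\lesssim g$ and $g\le a(\cK+1)$. By the IMS formula,
  $\re g^{2k}\cK\ge g^{2k}(g/a-C_k)\ge2g^{2k}-C_k'a^{2k}$, so that
  $\|g^k\Psi\|\lesssim a^k$ by \eqref{eq:agmon}. This applies to
  $1+\lambda^{11/12}\cM$ and to $\cF_y$. Since
  $\cF_\sharp^{2k}\lesssim\int\jb y^{-k/5}\cF_y^{2k}\,\mathrm dy$, we obtain
  the first bound for $k>15$, and hence for all $k$.

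  Let $M_k=\int\cF_y^k\,\mathrm dy$. The IMS formula for the partition of
  unity $\cF_y^k/M_{2k}^{1/2}$, together with \eqref{eq:stab2} and
  H\"older's inequality, gives for $k\geq 2$
  $$
  \cK+1\gtrsim M_{2k+1}/M_{2k}\ge(M_{2k}/M_2)^{1/(2k-2)}\gtrsim N^{-1/(k-1)}\cF .
  $$
  Here we used $M_2\lesssim N^2$ and $M_{2k}\gtrsim\cF^{2k}$. Thus
  $\cF\lesssim\lambda^{-\delta}(\cK+1)$ for every $\delta>0$, and we may
  take $g=\cF$ above.

  Finally, let $\cN=\sum_i(1-\sigma_i^{\epsilon/2})$, so that
  $\cN_\epsilon\le\cN\lesssim\cK+1$. The operator $\cN$ commutes with $H_0$
  and with $\cN_\epsilon$. For $0<\theta\le1$, Lemma \ref{calculus} shows
  that
  $e^{\theta\cN}w_{ij}e^{-\theta\cN}-w_{ij}\in\cO(\theta\kappa_{ij}^2)$.
  Since $\lambda\sum_{i<j}\kappa_{ij}^2\le\cF$, we find for
  $\theta=c\lambda^\delta$
  $$
  \re e^{\theta\cN}\cK e^{-\theta\cN}\ge\cK-C\theta\cF\ge\tfrac12\cK-1\ge c'\cN-2 .
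  $$
  Now \eqref{eq:agmon} with $A=e^{2\theta\cN}$ gives
  $\|e^{\theta\cN}\Psi\|\lesssim1$.
\end{proof}

We call a vector $\psi\in\gh^{\otimes N}$ \emph{tame} if it is obtained by
applying to $\Psi$ a sum of at most $\lambda^{-C}$ operators from $\cO(1)$,
each acting on at most $C$ particles. For tame vectors,
\begin{equation}\label{eq:tame}
  \|\cF^k\psi\|+\|\cN_\epsilon^k\psi\|+\|(\lambda^{11/12}\cM)^k\psi\|\prec\|\psi\| .
\end{equation}
To see this, recall that $\cF$ is a weight, and note that omitting $C$
particles changes $\cN_\epsilon$ and $\cM$ by at most $C$. Hence the left
side is $O(\lambda^{-C-1})$ for every $k$, and \eqref{eq:tame} follows
from Chebyshev's inequality. All vectors to which we apply \eqref{eq:tame}
below are tame by construction.

\begin{Lem}\label{veryfast}
  $\sum_i\|\Phi_i\Psi\|^2\prec\lambda^{-5/6}$ and
  $\sum_i\|\upsilon_i\Psi\|^2\prec\lambda^{7/6}$.
\end{Lem}

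\begin{proof}
  Since $\operatorname{div}(x\jb x^{-11/4})\ge\frac14\jb x^{-11/4}$, an
  integration by parts and \eqref{eq:stab2} give
  $$
  \sum_{i\ne l}(\Psi,\kappa_{il}^{11/4}\Psi)\le8\sum_i\|\cF\Psi\|\,\|p_i\Psi\|\prec\lambda^{-2/3}.
  $$
  By H\"older's inequality,
  $\Phi_i^2\le\cF^{3/2}(\sum_{l\ne i}\kappa_{il}^{11/4})^{1/2}$, and the
  first bound follows from the Schwarz inequality.

  The vector $\upsilon_i\Psi$ is antisymmetric in the particles other than
  $i$, and on such vectors $\cK\ge h_i$. Since $\upsilon$ is supported in
  $[3,\infty)$,
  $$
  \re(\upsilon_i^2\Psi,\cK\Psi)\ge3\|\upsilon_i\Psi\|^2-\lambda\|\upsilon_i\Psi\|\,\|[W,\upsilon_i]\Psi\|
  \ge2\|\upsilon_i\Psi\|^2-C\lambda^2\|\Phi_i\Psi\|^2 .
  $$
  Now apply \eqref{eq:agmon} with $A=\sum_i\upsilon_i^2$.
\end{proof}

\subsection{Proof of Proposition \ref{redux}}

The bound on $\cN_\epsilon$ is contained in \eqref{eq:stab1}. For a ground
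state $\Psi^0$ the same inequality gives $\cV\Psi^0\to0$. Thus
$\|a_s\Psi^0\|\to1$ and $(\cV-1)a_s\Psi^0=a_s\cV\Psi^0\to0$. With
$P^s=|\varphi_s\rangle\langle\varphi_s|$,
$$
(a_s\Psi^0,\cK a_s\Psi^0)=(a_s\Psi^0,[H,a_s]\Psi^0)
=\tfrac12\|a_s\Psi^0\|^2-\lambda\sum_{i\ne j}(\Psi^0,P^s_iw_{ij}\Psi^0).
$$
We have $P_1^sw_{12}\in\cO(\jb{x_1}^{-2}\jb{x_2}^{-1})$ and
$\sum_j\jb{x_j}^{-1}\le(N\cF_0)^{1/2}$. So the last term is
$O(\lambda^{1/2})$, and \eqref{eq:sudden} is a vacancy sequence.

Now let $\Psi_Z$ be any vacancy sequence. By \eqref{eq:stab1} there is an
operator $\cK'=\cK-\frac12\cV+o(1)$ with $0\le\cK'\le\cK+1$, and
$(\Psi_Z,\cK'\Psi_Z)\to0$. Hence $(\cK+1)^{-1/2}\cK'\Psi_Z\to0$, that is,
$(\cK+1)^{-1/2}(\cK-\frac12)\Psi_Z\to0$. If $\eta_Z\to0$ slowly enough, it
follows that $(\cK+1)^{1/2}\one(|\cK-\frac12|>\eta_Z)\Psi_Z\to0$. Let
$\Psi_Z'$ be the normalization of $\one(|\cK-\frac12|\le\eta_Z)\Psi_Z$.
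This is a vacancy sequence, and the second part of \eqref{eq:sharp}
follows from \eqref{eq:stab1}.\qed

%%%%%%%%%%%%%%%%%%%%%%

\section{Controlling the fast electrons}\label{s:fast}

\subsection{Removing the virtual collisions}\label{ss:dress}

Fix $0<\epsilon\le1/10$ and abbreviate
$$
\chi=\chi^\epsilon,\qquad\sigma=\sigma^{\epsilon/10},\qquad\pi=\one(h\le-\epsilon/5).
$$
Let $\tilde\chi\in C_{\rm c}^\infty((\epsilon/2,5))$ be real and equal to
$1$ on the support of $\chi$. We split
$[w_{12},\chi_1]\in\cO(\kappa_{12}^2)$ as
$$
[w_{12},\chi_1]=S+(1-\pi_2)[w_{12},\chi_1]\sigma_1\sigma_2+[w_{12},\chi_1](1-\sigma_1\sigma_2),
$$
where, because $\chi\sigma=0$,
$$
S:=\pi_2[w_{12},\chi_1]\sigma_1\sigma_2=-\chi_1\pi_2w_{12}\sigma_1\sigma_2\in\cO(\jb{x_1}^{-2}\jb{x_2}^{-2}).
$$
The operator $S$ describes Auger transitions. The second term is
non-resonant, since $\epsilon-\epsilon/5>2\epsilon/5$. By Lemma
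\ref{homological} it equals $[h_1+h_2,G]$ for a regular
$G\in\cO(\kappa_{12}^2)$ with $\tilde\chi_1G=G$ and $\pi_2G=0$. We define
$$
D_i:=\chi_i-\lambda G_i,\qquad u_i:=D_i\Psi .
$$
Then $u_i=\tilde\chi_iu_i\in H^2(\R^{3N})$, and $[H,D_i]=\lambda(S_i+R_i)$
with
$$
R_i=\sum_{l\ne i}R_{il},\qquad R_{il}:=[w_{il},\chi_i](1-\sigma_i\sigma_l)-\lambda[W,G_{il}].
$$
Consequently,
\begin{equation}\label{eq:u}
  (\ri\partial_t-H)u_i=-\lambda(S_i+R_i)\Psi .
\end{equation}

We collect the bounds that we need. Let $\psi$ be tame. For every weight
$m$,
\begin{equation}\label{eq:dress}
  \|m(D_j-\chi_j)\psi\|\lesssim\lambda\|m\Phi_j\psi\|.
\end{equation}
By Lemma \ref{veryfast} and $\sum_i\jb{x_i}^{-2}\Phi_i^2\le\cF_\sharp^3$,
this implies
\begin{equation}\label{eq:undress}
  \sum_i\|u_i-\chi_i\Psi\|^2\prec\lambda^{7/6},\qquad
  \sum_i\|\jb{x_i}^{-1}(u_i-\chi_i\Psi)\|^2\lesssim\lambda^2 .
\end{equation}
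Since $\sum_i\chi_i^2\le\cN_\epsilon$, we have $\sum_i\|u_i\|^2\lesssim1$
at all times, and $\sum_i\|u_i\|^2\to0$ at $t=0$. If $m$ depends on at
most two particles and $m\psi$ is tame, then
\begin{equation}\label{eq:count}
  \sum_j\|m\chi_j\psi\|^2+\sum_j\|mD_j\psi\|^2\prec\|m\psi\|^2 .
\end{equation}
Indeed, $m$ commutes with all but two of the $\chi_j$, so this follows from
\eqref{eq:tame} and \eqref{eq:dress}. For the sources in \eqref{eq:u} we
have
\begin{align}
  \sum_i\|\jb{x_i}S_i\psi\|^2&\lesssim\|\cF_0^{3/2}\psi\|^2,\label{eq:S}\\
  \sum_{i\ne l}\|\kappa_{il}^{-1}R_{il}\psi\|^2&\prec\cI_{\epsilon/10}[\psi]+\lambda\|\psi\|^2 .\label{eq:R}
\end{align}
The second bound follows from
$1-\sigma_i\sigma_l=(1-\sigma_i)+\sigma_i(1-\sigma_l)$, from
\eqref{eq:commW} and from
$\lambda^2\sum_{i\ne l}\kappa_{il}^2\le\lambda\cF$. Next, for any
$\epsilon'$,
\begin{equation}\label{eq:Iu}
  \sum_i\cI_{\epsilon'}[u_i]\prec\cI_{\epsilon'}[\Psi]+\lambda .
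\end{equation}
Here we may replace $u_i$ by $\chi_i\Psi$, because of \eqref{eq:undress}
and $\cI_{\epsilon'}[\psi]\prec\|\psi\|^2$. Then we commute $\chi_i$ with
$1-\sigma_j^{\epsilon'}$ and use \eqref{eq:count}.

Finally, with $\mu(x)=\jb x^{-49/48}$ we put
$$
\tilde I:=\lambda\int_0^T\sum_{i\ne l}\|\kappa_{il}u_i\|^2\dt,\qquad
J:=\int_0^T\sum_i\|\mu(x_i)^{1/2}u_i\|^2\dt .
$$
From $1-\sigma^\epsilon=\chi+\upsilon$, Lemma \ref{veryfast},
\eqref{eq:undress} and $\lambda T=\tau/\lambda$ we obtain
\begin{equation}\label{eq:II}
  \tilde I\prec I_\epsilon+\lambda^{1/6},\qquad I_\epsilon\prec\tilde I+\lambda^{1/6}.
\end{equation}
Also $I_\epsilon\lesssim I_{\epsilon/10}$, because
$1-\sigma^\epsilon=(1-\sigma^\epsilon)(1-\sigma)$.

\subsection{Local decay}

Let $b\in\cO(m)$ be a regular self-adjoint one-particle operator with
$m\le1$. We differentiate $(u_i,b_iu_i)$ using \eqref{eq:u}, and we bound
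the terms with $[W,b_i]$, $R_i$ and $S_i$ by Lemma \ref{calculus},
\eqref{eq:R} and \eqref{eq:S}, respectively. Since $\lambda^2T=\tau$, the
Schwarz inequality gives
\begin{multline}\label{eq:balance}
  \bigg|\sum_i(u_i,b_iu_i)\Big|_0^T-\int_0^T\sum_i(u_i,\ri[h,b]_i\,u_i)\dt\bigg|\\
  \lesssim\bigg(\int_0^T\sum_i\|\jb{x_i}^{-1}m(x_i)u_i\|^2\dt\bigg)^{1/2}+\mathcal E ,
\end{multline}
where $\mathcal E$ does not depend on $b$ and satisfies
\begin{equation}\label{eq:E}
  \mathcal E\prec(I_\epsilon+\lambda^{1/6})^{1/2}(1+I_{\epsilon/10})^{1/2}.
\end{equation}

\begin{Lem}\label{localdecay}
  $J\lesssim1+\mathcal E$. In particular, $J\prec1+I_{\epsilon/10}$.
\end{Lem}

\begin{proof}
  For $\ell\ge1$ let $\mu_\ell=\mu(\cdot/\ell)$, $r=|x|$ and
  $g(r)=r^{-1}\int_0^r\mu_\ell$. The vector field $gx$ is smooth and
  bounded, and its Jacobian has the eigenvalues $\mu_\ell$ and
  $g\ge\mu_\ell$. Therefore $A=\re(gx\cdot p)$ satisfies
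  \begin{align*}
    \ri[h,A]&\ge p\cdot\mu_\ell\,p-g/r-C\ell^{-2}\mu_\ell\\
    &\ge2\mu_\ell^{1/2}h\,\mu_\ell^{1/2}+(2\mu_\ell-g)/r-C'\ell^{-2}\mu_\ell .
  \end{align*}
  The middle term is non-negative for $r\le\ell$ and at least
  $-C\mu_\ell/\ell$ for $r\ge\ell$. If $u=\tilde\chi(h)u$ and
  $v=\mu_\ell^{1/2}u$, then
  $\|\one(h\le\epsilon/2)v\|\le\|[\mu_\ell^{1/2},\tilde\chi(h)]u\|\le C\ell^{-1}\|v\|$.
  So $(u,\ri[h,A]u)\ge\frac\epsilon2\|v\|^2$ if $\ell$ is large. We fix
  such an $\ell$ and apply \eqref{eq:balance} with
  $b=\tilde\chi(h)A\tilde\chi(h)$. This gives
  $J\lesssim1+J^{1/2}+\mathcal E$.
\end{proof}

\subsection{Encounters of two fast electrons}

Two fast electrons may travel side by side. The next lemma shows that
quantum dispersion separates them quickly enough.

\begin{Lem}\label{fastfast}
  $\lambda\int_0^T\sum_{i\ne j}\|\kappa_{ij}\chi_i\chi_j\Psi\|^2\dt\prec\lambda^{1/6}(1+I_{\epsilon/10})$.
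\end{Lem}

\begin{proof}
  In this proof $\sum$ denotes the sum over $i\ne j$.

  \emph{Step 1.} Let $v_{ij}=D_ju_i$. Since
  $v_{ij}-\chi_i\chi_j\Psi=(D_j-\chi_j)u_i+\chi_j(u_i-\chi_i\Psi)$, the
  bounds \eqref{eq:dress}--\eqref{eq:count} give $\sum\|v_{ij}\|^2\prec1$
  and
  \begin{equation}\label{eq:v}
    \sum\|v_{ij}-\chi_i\chi_j\Psi\|^2\prec\lambda,\qquad
    \sum\|\kappa_{ij}(v_{ij}-\chi_i\chi_j\Psi)\|^2\prec\lambda^{7/6}.
  \end{equation}
  The first of these and \eqref{eq:count} imply
  \begin{equation}\label{eq:v1}
    \lambda\int_0^T\sum\|(\Phi_i+\Phi_j)^{1/2}v_{ij}\|^2\dt\prec1+I_\epsilon .
  \end{equation}
  Moreover,
  \begin{equation}\label{eq:v2}
    \int_0^T\sum\left(\|\jb{x_i}^{-1}v_{ij}\|^2+\|\jb{x_j}^{-1}v_{ij}\|^2\right)\dt\prec1+J .
  \end{equation}
  For the first term this is \eqref{eq:count}. For the second one we write
  $$
  v_{ij}=D_i\chi_j\Psi-\lambda[\chi_j,G_{ij}]\Psi+(D_j-\chi_j)u_i .
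  $$
  The first summand is handled by \eqref{eq:count} and \eqref{eq:undress}.
  The other two contribute $\prec\lambda^2$ to the integrand, because
  $\sum_j\jb{x_j}^{-2}\le\cF$ and $\sum_i\kappa_{ij}^4\le\cF$.

  \emph{Step 2.} We have
  $$
  (\ri\partial_t-H)v_{ij}=-\lambda(S_j+R_j)u_i-\lambda D_j(S_i+R_i)\Psi .
  $$
  By \eqref{eq:count}--\eqref{eq:Iu} the terms on the right side satisfy
  \begin{gather*}
    \sum\left(\|\jb{x_j}S_ju_i\|^2+\|\jb{x_i}D_jS_i\Psi\|^2\right)\prec1,\\
    \lambda\int_0^T\sum\Big(\sum_{l\ne j}\|\kappa_{jl}^{-1}R_{jl}u_i\|^2
    +\sum_{l\ne i}\|\kappa_{il}^{-1}D_jR_{il}\Psi\|^2\Big)\dt\prec1+I_{\epsilon/10}.
  \end{gather*}
  Let $B\in\cO(1)$ be a regular self-adjoint two-particle operator. We
  differentiate $\sum(v_{ij},B_{ij}v_{ij})$, pair these two bounds with
  \eqref{eq:v2} and \eqref{eq:v1}, respectively, and estimate the term
  with $[W,B_{ij}]$ by \eqref{eq:v1}. In view of Lemma \ref{localdecay}
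  this gives
  \begin{equation}\label{eq:balance2}
    \bigg|\int_0^T\sum(v_{ij},\ri[h_i+h_j,B_{ij}]v_{ij})\dt\bigg|\prec1+I_{\epsilon/10}.
  \end{equation}

  \emph{Step 3.} For $d\ge1$ let $g(x)=(d^2+|x|^2)^{1/2}$ and
  $A=\re\left(\nabla g(x_1-x_2)\cdot(p_1-p_2)\right)$. The function $g$ is
  convex, $|\nabla g|\le1$ and $-\Delta^2g=15d^4g^{-7}$. Hence
  $$
  \ri[h_1+h_2,A]\ge d^{-3}\one(|x_1-x_2|\le d)-|x_1|^{-2}-|x_2|^{-2}.
  $$
  We apply \eqref{eq:balance2} with
  $B=\tilde\chi_1\tilde\chi_2A\tilde\chi_1\tilde\chi_2$ and put
  $\tilde v_{ij}=\tilde\chi_i\tilde\chi_jv_{ij}$. The two negative terms
  are controlled by Lemma \ref{calculus} and \eqref{eq:v2}. Thus, uniformly
  in $d$,
  $$
  \int_0^T\sum\|\one(|x_i-x_j|\le d)\tilde v_{ij}\|^2\dt\prec d^3(1+I_{\epsilon/10}).
  $$
  We multiply by $d^{-2}$ and sum over dyadic $d\le\lambda^{-2/3}$. At
  larger distances we use $\kappa_{ij}^2\lesssim\lambda^{4/3}$. This yields
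  $\lambda\int_0^T\sum\|\kappa_{ij}\tilde v_{ij}\|^2\dt\prec\lambda^{1/3}(1+I_{\epsilon/10})$,
  and the lemma follows from the second bound in \eqref{eq:v}.
\end{proof}

\subsection{Proof of Proposition \ref{impulse}}

Put $I^*=1+I_{\epsilon/100}$. We shall prove that
\begin{equation}\label{eq:recursion}
  I_\epsilon\prec\lambda^{1/24}I^* .
\end{equation}
Since trivially $I_{\epsilon'}\prec\lambda^{-1}$ for every $\epsilon'$, the
proposition follows by applying \eqref{eq:recursion} twenty-five times.
Recall that $\tilde I+J\prec I^*$.

\emph{Step 1. Reduction to distant encounters with slow electrons.} Let
$$
\Theta(x,y)=\left(1-\sigma^1(|x|/2r_0)\right)\sigma^1(4|x-y|/|x|),\qquad\Theta_{ij}=\Theta(x_i,x_j).
$$
The first and second derivatives of $\Theta$ are $O(\jb x^{-1})$. On its
support, $|y|\ge r_0$ and $|x|$ is comparable to $|y|$. By \eqref{eq:II} it
suffices to bound the contributions to $\tilde I$ of the three terms in
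$$
u_i=(1-\Theta_{ij})u_i+\Theta_{ij}(1-\sigma_j)u_i+\Theta_{ij}\sigma_ju_i .
$$
Since $N\le r_0^2$,
$$
\sum_{j\neq i}(1-\Theta_{ij})^2\kappa_{ij}^2\le\cF\,\one(|x_i|\le4r_0)+\frac{16N}{|x_i|^2}\one(|x_i|>4r_0)
\lesssim r_0^{49/48}\cF\mu(x_i).
$$
So the first term contributes $\prec\lambda r_0^{49/48}J\le\lambda^{1/7}J$.

In the second term we replace $u_i$ by $\chi_i\Psi$ and $1-\sigma_j$ by
$\chi_j^{\epsilon/10}$. By \eqref{eq:undress} and Lemma \ref{veryfast} the
error is $\prec\lambda^{1/6}$. Since
$\chi=(1-\sigma^\epsilon)\chi^{\epsilon/10}$, Lemma \ref{fastfast} with
$\epsilon/10$ in place of $\epsilon$ shows that this term contributes
$\prec\lambda^{1/6}I^*$.

For the third term, write $\tilde\chi(p^2/2)$ as a finite sum of real
functions $\zeta\in C_{\rm c}^\infty(\R^3)$, each supported in a half-space
$\{e\cdot p\ge\frac9{10}\sqrt\epsilon\}$ with a unit vector $e$. Let
$\omega(p)=\sigma(p^2/2)$. By Lemma \ref{calculus},
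$$
\Theta_{12}\sigma_2\tilde\chi_1-\sum_\zeta\zeta(p_1)\omega(p_2)\Theta_{12}\in\cO(\jb{x_1}^{-1}),
$$
and this difference contributes $\prec\lambda J$. It remains to show, for
each $\zeta$, that
\begin{equation}\label{eq:goal}
  \int_0^T\sum_{i\ne j}\|\kappa_{ij}\zeta(p_i)\omega(p_j)\Theta_{ij}u_i\|^2\dt\prec\lambda^{-23/24}I^* .
\end{equation}

\emph{Step 2. The observable.} Let $\eta=\sqrt\epsilon/20$ and
$$
q_k(y)=\frac{\sin(\eta y+k)}{\eta y+k}\quad(k=0,1),\qquad g(y)=\int_{-\infty}^y(q_0^2+q_1^2).
$$
Then $g$ is bounded and $g'(y)\gtrsim\jb y^{-2}$. The Fourier transforms of
$q_k$ and $g$ are supported in $[-\eta,\eta]$ and $[-2\eta,2\eta]$,
respectively. We evaluate these functions at $e\cdot(x_1-x_2)$ and define
the regular operators
$$
B^0=\zeta(p_1)\omega(p_2)\,g\,\omega(p_2)\zeta(p_1),\qquad B=\Theta_{12}B^0\Theta_{12}
$$
in $\cO(1)$. In effect, $B_i$ counts the slow electrons that electron $i$
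has overtaken. We have
$\frac\ri2[p_1^2+p_2^2,g]=\sum_kq_k\,e\cdot(p_1-p_2)\,q_k$. On the range of
$q_k\zeta(p_1)\omega(p_2)$,
$$
e\cdot(p_1-p_2)\ge\left(\tfrac9{10}-\sqrt{2/5}-\tfrac1{10}\right)\sqrt\epsilon>0 .
$$
Therefore
\begin{equation}\label{eq:positive}
  \tfrac\ri2[p_1^2+p_2^2,B^0]\gtrsim\zeta(p_1)\omega(p_2)\,\kappa_{12}^2\,\omega(p_2)\zeta(p_1).
\end{equation}

We integrate the derivative of $\sum_{i\ne j}(u_i,B_{ij}u_i)$ over $[0,T]$.
By \eqref{eq:positive}, one of the resulting terms dominates the left side
of \eqref{eq:goal}. We now bound all the others.

\emph{Step 3. Terms controlled by the number of outer electrons.} For fixed
$i$, at most $\cM$ of the points $(x_i,x_j)$ lie in the support of
$\Theta$. So, by \eqref{eq:tame}, the sum over $j$ costs a factor
$M:=\lambda^{-11/12}$ in each of the following estimates.

The boundary terms are $\prec M$. The sources in \eqref{eq:u} contribute
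$\prec M(J^{1/2}+(\tilde II^*)^{1/2})$, by \eqref{eq:S} and \eqref{eq:R}.
The commutators of $B_{ij}$ with $\lambda w_{il}$, $l\ne i$, contribute
$\prec M\tilde I$, and those with $|x_i|^{-1}+|x_j|^{-1}$ contribute
$\prec MJ$. The commutators of the kinetic energy with $\Theta_{ij}$
contribute
$$
\prec M\int_0^T\sum_i\|\jb{x_i}^{-1/2}u_i\|^2\dt\lesssim M(T^{1/48}J+1),
$$
because $\jb x^{-1}\le T^{1/48}\mu(x)+T^{-1}$. All of these terms are
$\prec\lambda^{-23/24}I^*$.

\emph{Step 4. The forces on the slow electron.} We are left with the
commutators $\lambda[w_{jl},B_{ij}]$ with $l\ne i,j$. Let
$\sigma'=\sigma^{\epsilon/100}$ and $\omega'(p)=\sigma'(p^2/2)$. The function
$\omega$ equals $1$ on the $2\eta$-neighborhood of the support of
$\omega'$. Hence the factors $\omega(p_2)$ in $B^0$ can be omitted whenever
$B^0$ is multiplied by $\omega'(p_2)$ from either side. Since
$\zeta(p_1)g\zeta(p_1)$ commutes with $w_{23}$, it follows that
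$$
\omega'(p_2)[w_{23},B^0]\,\omega'(p_2)=0 .
$$
As $[w_{23},B^0]\in\cO(\kappa_{23}^2)$, we conclude that
\begin{equation}\label{eq:third}
  |(u_i,[w_{jl},B_{ij}]u_i)|\lesssim\|\kappa_{jl}\Theta_{ij}u_i\|\,\|\kappa_{jl}(1-\omega'(p_j))\Theta_{ij}u_i\| .
\end{equation}
The square of the first factor, summed over $i,j,l$, is $\prec M$. In the
second factor we use
$(1-\omega'(p_j))\Theta_{ij}-\Theta_{ij}(1-\sigma_j')\in\cO(\jb{x_i}^{-1})$.
Its square, summed over $i,j,l$, is therefore
$$
\prec\sum_i\cI_{\epsilon/100}[u_i]+N\sum_i\|\jb{x_i}^{-1}u_i\|^2 .
$$
By \eqref{eq:Iu} the time integral of this expression is
$\prec\lambda^{-1}I^*$. So the terms \eqref{eq:third} contribute
$$
\prec\lambda\,(TM)^{1/2}(\lambda^{-1}I^*)^{1/2}\lesssim\lambda^{-23/24}I^* .
$$
This proves \eqref{eq:goal}, and hence \eqref{eq:recursion}.\qed

\medskip

Proposition \ref{impulse}, \eqref{eq:E}, Lemma \ref{localdecay} and
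\eqref{eq:undress} imply that, for every $\epsilon$,
\begin{equation}\label{eq:smooth}
  \mathcal E\to0,\qquad J\lesssim1,\qquad\Av\sum_i\|\jb{x_i}^{-1}\chi_i\Psi\|^2\lesssim\lambda^2 .
\end{equation}

\subsection{Absence of incoming waves}

Let $\hat x=x/|x|$. Fix a real, smooth, rotation invariant function
$q(x,p)$ with compact support in
$\{1<|x|<2,\ |p|<2,\ \hat x\cdot p<-\frac12\}$ such that
$q(x,-k\hat x)=1$ for $|x|=\frac32$ and $2^{-1/2}\le k\le1$. Let $q^L$ be
the Weyl quantization of $q(x/L,p)$.

\begin{Lem}\label{incoming}
  There is a constant $C$ such that for all $L\ge1$,
  $$
  \limsup_{Z\to\infty}\frac1L\int_0^T\sum_i\|q^L_iu_i\|^2\dt\le CL^{-1/4}.
  $$
\end{Lem}

\begin{proof}
  Let $\theta$ be smooth with $\theta=0$ on $[0,1]$, $\theta'>0$ on
  $(1,2)$ and $\theta=1$ on $[2,\infty)$. Consider the symbol
  $$
  \mathsf b(x,p)=\theta(|x|/L)\,\sigma^1(|p|/2)\,\sigma^1(2+2\hat x\cdot p)\ge0 ,
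  $$
  which is supported in $\{\hat x\cdot p\le0\}$. Since
  $p\cdot\nabla_x(\hat x\cdot p)\ge0$, we have
  $-p\cdot\nabla_x\mathsf b\ge cL^{-1}q(x/L,p)^2$ with $c>0$. Let $b$ be the
  Weyl quantization of $\mathsf b$, so that $\frac\ri2[p^2,b]$ has the symbol
  $p\cdot\nabla_x\mathsf b$. We use the Weyl calculus for the metric
  $(L^2+|x|^2)^{-1}\mathrm dx^2+\mathrm dp^2$, whose Planck function is
  comparable to $(L+|x|)^{-1}$. The sharp G\aa rding inequality
  \cite[Theorem 18.6.7]{Hormander} gives, uniformly in $L$,
  $$
  b\ge-CL^{-1},\qquad-\tfrac\ri2[p^2,b]\ge cL^{-1}(q^L)^2-C(L+|x|)^{-2}.
  $$
  Moreover, $b$ is regular in $\cO(m)$ with
  $m=\min\{1,(\jb x/L)^{1/4}\}$, and so
  $[|x|^{-1},b]\in\cO(L^{-1/4}\mu)$. The lemma now follows from
  \eqref{eq:balance} and \eqref{eq:smooth}, because $\sum_i\|u_i\|^2\to0$ at
  $t=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%

\section{The golden rule}\label{s:golden}

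\subsection{The state of the core}

It suffices to prove Propositions \ref{rate1} and \ref{rate2} along a
subsequence of any given subsequence. Since $\|a(g)\|=\|g\|$, we may
therefore assume that
$$
\jb M:=\lim_{Z\to\infty}\Av(\Psi,M\Psi)
$$
exists for every polynomial $M$ in the creation and annihilation operators.
We put
$$
\varrho_{ss'}=\jb{a_sa_{s'}^*},\qquad v=\Tr\varrho=\jb\cV,
$$
and we introduce the weights
$$
m_2=\jb{x_1}^{-2}\jb{x_2}^{-2},\qquad m_3=m_2\,(\kappa_{13}^2+\kappa_{23}^2).
$$

\begin{Lem}\label{core}
  {\rm(a)} $\jb{a^*(g)a(g)}=0$ if $\Pi g=0$, and
  $\jb{a_sa_s^*a_\alpha a_\alpha^*}=0$ for all $s$ and $\alpha$.

  {\rm(b)} Let $k\in\{2,3\}$ and $X\in\cO(m_k)$. Then
  $\jb{\widehat X}=\lim\Av(\Psi,\widehat X\Psi)$ exists. If $X^r\to X$
  strongly and $X^r\in\cO(m_k)$ uniformly, then
  $\jb{\widehat{X^r}}\to\jb{\widehat X}$.

  {\rm(c)} For such $X$, and for every monomial $M$ with at most three
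  creation and as many annihilation operators, $\jb{\widehat X}$ and $\jb M$
  do not change if the operator is conjugated with $e^{\ri\theta\cV}$,
  $\theta\in\R$.
\end{Lem}

Part (b) allows us to extend identities from monomials to operators in
$\cO(m_k)$. Indeed, let $E^r$ be projections of finite rank in $\gh$ that
commute with all $\one_z$ and tend strongly to $1$. Then
$X^r=(E^r)^{\otimes k}X(E^r)^{\otimes k}$ is admissible in (b), and
$\widehat{X^r}$ is a polynomial.

\begin{proof}
  (a) Let $g=(1-\sigma^\epsilon(h))g_0$ with $g_0\in C_{\rm c}^\infty$. Then
  $\|a(g)\Psi\|^2\lesssim\sum_i\|\jb{x_i}^{-1}(\chi^\epsilon_i+\upsilon_i)\Psi\|^2$,
  whose average tends to zero by \eqref{eq:smooth} and Lemma \ref{veryfast}.
  Such $g$ are dense in $\ker\Pi$.

  The projection $E=a_sa_s^*a_\alpha a_\alpha^*$ commutes with $H_0$, and
  $\|[W,E]\Psi\|\prec1$. By \eqref{eq:stab1} and \eqref{eq:sharp}, uniformly
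  in $t$,
  $$
  |e_\alpha|\,\|E\Psi\|^2\le(E\Psi,(\cK-\tfrac12)E\Psi)+o(1)\le\eta_Z+\lambda\|[W,E]\Psi\|+o(1)\to0 .
  $$

  (b) Let $\gamma^{(k)}$ be the time-averaged $k$-particle density matrix,
  so that $\Av(\Psi,\widehat X\Psi)=\Tr\gamma^{(k)}X$. It suffices to show
  that the operators $m_k^{1/2}\gamma^{(k)}m_k^{1/2}$ are relatively compact
  in the trace class, because the monomials determine the limit. The sum of
  $m_k\jb{\mathbf x}^{1/10}$ over all $k$-tuples of particles is
  $\lesssim\cF_\sharp^k$. By Lemma \ref{moments} we may thus replace
  $m_k^{1/2}$ by $\one_B^{\otimes k}$, where $B$ is a fixed ball. By Lemma
  \ref{veryfast} we may then replace $\one_B$ by
  $\one_B(1-\upsilon(h))$. This is the product of the compact operator
  $\one_B(1-\upsilon(h))\jb x$ with $\jb x^{-1}$, and
  $\Tr\gamma^{(k)}(\jb x^{-2})^{\otimes k}$ is bounded. This proves (b).

  (c) It suffices to consider normally ordered monomials and, by (a), only
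  those built from eigenfunctions of $h$. Then $[H_0,M]=e_MM$ with
  $e_M\in\R$. Since $\Av(\Psi,[H,M]\Psi)=O(1/T)$ and $\|[W,M]\Psi\|\prec1$,
  we have $\jb M=0$ unless $e_M=0$. The total energy of at most three
  orbitals, exactly $j$ of which are in the K-shell, lies in
  $[-\frac j2-\frac38,-\frac j2]$. These intervals are disjoint, so $e_M=0$
  implies $[\cV,M]=0$.
\end{proof}

\subsection{The Auger wave}

From now on $\epsilon=1/10$. For $g\in\gh$ consider the two-particle
operator
$X^g=|g\otimes\varphi_s\rangle\langle\varphi_\alpha\otimes\varphi_\beta|$. Then
$\sqrt NX_1^g\Psi=g\otimes a_s^*a_\beta a_\alpha\Psi$, and therefore
$\sum_i\|X_i^g\Psi\|^2\le\|g\|^2$. We call a family $z=(z_i)$ of
time-dependent vectors \emph{admissible} if
$$
\Av\sum_i\|\jb{x_i}^{-1}z_i\|^2\lesssim1 .
$$
For such a family we define $[z]_{s\alpha\beta}\in\gh$ by
$$
(g,[z]_{s\alpha\beta})=\Av\sum_i(X_i^g\Psi,z_i)\qquad\text{for all}\ g\in\gh .
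$$
For every bounded one-particle operator $b$ we have
\begin{equation}\label{eq:bracket}
  b\,[z]_{s\alpha\beta}=[(b_iz_i)]_{s\alpha\beta},\qquad
  \|b\,[z]_{s\alpha\beta}\|^2\le\Av\sum_i\|b_iz_i\|^2 .
\end{equation}
In particular, $[z]_{s\alpha\beta}$ is bounded in $\jb xL^2$. We denote weak
convergence in this space by $\rightharpoonup$.

The part of the interaction which is responsible for the decay is
$$
Y:=Q_1P_2w_{12}Q_1Q_2=Q_1[P_2,w_{12}]Q_1Q_2\in\cO(m_2).
$$
Let $\Pi^n$ be the projection onto the first $n$ shells, that is, onto the
$n$ lowest eigenspaces of $h$. Let $\sum^n$ denote the sum over $s$ and
over those $\alpha<\beta$ which belong to these shells.

\begin{Lem}\label{amplitudes}
  {\rm(a)} Let $X=Y$ or $X=Y\sigma_1\sigma_2$, and let $z$ be admissible with
  $Q_iz_i=z_i$. Then
  $$
  \lim_{n\to\infty}\limsup_{Z\to\infty}\Big|\Av\sum_i(z_i,X_i\Psi)-\sum\nolimits^n([z]_{s\alpha\beta},F_{s\alpha\beta})\Big|=0 .
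  $$
  {\rm(b)} If $X\in\cO(\kappa_{12}^2)$, then $(X_i\Psi)$ is admissible, and
  for $g\in C_{\rm c}^\infty$
  $$
  (g,[(X_i\Psi)]_{s\alpha\beta})\to\sum_{s'}\varrho_{ss'}
  \left(g\otimes\varphi_{s'},X(\varphi_\alpha\otimes\varphi_\beta-\varphi_\beta\otimes\varphi_\alpha)\right).
  $$
\end{Lem}

\begin{proof}
  (a) If $X$ is replaced by $X\Pi_1^n\Pi_2^n$, the two expressions coincide,
  by the antisymmetry of $\Psi$. Let $X'=X(1-\Pi_1^n\Pi_2^n)$. Since
  $X'=P_2X'$ and since $\sum_{j\ne i}P_j\le2$ on vectors that are
  antisymmetric in the particles $j\ne i$,
  $$
  \sum_i\|\jb{x_i}X_i'\Psi\|^2\le2\sum_{i\ne j}\|\jb{x_i}X'_{ij}\Psi\|^2
  \lesssim\sum_{i\ne j}\|\jb{x_i}^{-1}\jb{x_j}^{-1}(1-\Pi_i^n\Pi_j^n)\Psi\|^2 .
  $$
  By Lemma \ref{core}(a),
  $\jb{a^*(g)a^*(g')a(g')a(g)}\le\|\Pi g\|^2\|\Pi g'\|^2$. We write
  $1-\Pi_1^n\Pi_2^n=(1-\Pi_1^n)+\Pi_1^n(1-\Pi_2^n)$, expand in an orthonormal
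  basis adapted to the $E^r$, and use Lemma \ref{core}(b). This shows that
  the limit of the time average of the right side is at most
  $4\Tr\jb x^{-2}\Pi\cdot\Tr\jb x^{-2}(\Pi-\Pi^n)$, which tends to zero as
  $n\to\infty$.

  (b) Admissibility follows as in \eqref{eq:undress}. The operator
  $\sum_i(X_i^g)^*X_i$ is the sum of a two-particle and a three-particle
  operator of the kind considered in Lemma \ref{core}(b). So we may assume
  that $X=|g_0\otimes g_1\rangle\langle g_2\otimes g_3|$. Then the limit is
  $$
  (g,g_0)\,\jb{a_\alpha^*a_\beta^*a_s\,a^*(g_1)a(g_3)a(g_2)} .
  $$
  By Lemma \ref{core}(c) we may replace $g_1,g_2,g_3$ by $Pg_1,Qg_2,Qg_3$.
  We now anticommute $a_\alpha^*$ and $a_\beta^*$ to the right. Every term
  in which one of them survives also contains $a^*(Pg_1)$, and it vanishes
  by Lemma \ref{core}(a) and the Schwarz inequality. What remains is
  $$
  (g,g_0)\,\jb{a_sa^*(Pg_1)}\left((g_2,\varphi_\alpha)(g_3,\varphi_\beta)-(g_2,\varphi_\beta)(g_3,\varphi_\alpha)\right),
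  $$
  as claimed.
\end{proof}

\begin{Lem}\label{wave}
  The family $\lambda^{-1}u=(\lambda^{-1}u_i)$ is admissible, and
  $$
  [\lambda^{-1}u]_{s\alpha\beta}\rightharpoonup U_{s\alpha\beta}
  :=-\sum_{s'}\varrho_{ss'}(h-E_{\alpha\beta}-\ri0)^{-1}\chi(h)F_{s'\alpha\beta}.
  $$
\end{Lem}

\begin{proof}
  Admissibility follows from $J\lesssim1$ and $\lambda^2T=\tau$. Let $U$ be
  a weak limit point of $[\lambda^{-1}u]_{s\alpha\beta}$, and let
  $g\in C_{\rm c}^\infty(\R^3:\mathbb C^2)$. We have
  $[h_1+h_2,X^g]=X^{g'}$ with $g'=(h-E_{\alpha\beta})g$. By \eqref{eq:u},
  $$
  \ri\partial_t(X_i^g\Psi,u_i)=(X_i^{g'}\Psi,u_i)+\lambda([W,X_i^g]\Psi,u_i)-\lambda(X_i^g\Psi,(S_i+R_i)\Psi).
  $$
  We sum over $i$, average over time and divide by $\lambda$. The left side
  becomes $O(\lambda)$. The term with $W$ is $\prec\lambda$, because
  $\sum_i\|\jb{x_i}[W,X_i^g]\Psi\|^2\prec1$ by \eqref{eq:commW} and Lemma
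  \ref{schur}. The term with $R_i$ tends to zero, because
  $\Av\sum_i\|R_i\Psi\|^2\prec\lambda$ by \eqref{eq:R} and Proposition
  \ref{impulse}. The term with $S_i$ is computed in Lemma
  \ref{amplitudes}(b). We obtain
  $$
  (h-E_{\alpha\beta})U=-\sum_{s'}\varrho_{ss'}\chi(h)F_{s'\alpha\beta}
  $$
  in the sense of distributions on $\R^3$. Moreover, Lemma \ref{incoming}
  and \eqref{eq:bracket} give $L^{-1}\|q^LU\|^2\to0$ as $L\to\infty$.

  This is Sommerfeld's radiation condition. Indeed, the right side of the
  equation decays rapidly. So each partial wave of $U$ has the form
  $r^{-1}(c_+e^{\ri\phi(r)}+c_-e^{-\ri\phi(r)})+O(r^{-2})$ as $r\to\infty$,
  where $\phi(r)=kr+k^{-1}\log r$ and $k=\sqrt{2E_{\alpha\beta}}$. The
  operator $q^L$ commutes with rotations. By stationary phase, the
  contribution of this partial wave to $L^{-1}\|q^LU\|^2$ tends to
  $|c_-|^2\int_1^2q(re,-ke)^2\,\mathrm dr$, where $|e|=1$. Hence $c_-=0$.
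  The same is true for $U_{s\alpha\beta}$. The solution of the homogeneous
  radial equation which is regular at the origin is real up to a factor,
  and so it has $c_-\ne0$. Thus $U=U_{s\alpha\beta}$.
\end{proof}

We shall use the following consequence of spin invariance. Let $\phi(h)$ be
a function of $h$, possibly involving a boundary value of the resolvent,
and let $\alpha<\beta$ run through two given shells. Then the $2\times2$
matrix $\sum(\phi(h)F_{s'\alpha\beta},F_{s\alpha\beta})$ commutes with
$SU(2)$ and is therefore a multiple of the identity. In particular, for
real $f\in C_{\rm c}^\infty$ and for $f=1$,
\begin{equation}\label{eq:flux}
  \lim_{n\to\infty}2\im\sum\nolimits^n(f(h)^2U_{s\alpha\beta},F_{s\alpha\beta})
  =v\sum_{\alpha<\beta}\Gamma_{\alpha\beta}f(E_{\alpha\beta})^2 .
\end{equation}

\subsection{Proof of Proposition \ref{rate1}}

\emph{Step 1.} We write $W=\sum_{r=-2}^2W^{(r)}$, where $W^{(r)}$ adds $r$
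electrons to the K-shell. Explicitly, $W^{(1)}=\widehat Y+\widehat{Y'}$ and
$W^{(2)}=\widehat{Y''}$ with $Y'=P_1P_2w_{12}Q_1P_2$ and
$Y''=\frac12P_1P_2w_{12}Q_1Q_2$. The Schr\"odinger equation gives
\begin{equation}\label{eq:current}
  (\Psi,\cV\Psi)\Big|_0^T=-2\tau\lambda^{-1}\sum_{r=1,2}r\,\im\Av(\Psi,W^{(r)}\Psi).
\end{equation}
Let $\varsigma=\sigma^{1/10}$, so that $1=\varsigma+\chi+\upsilon$ and
$\varsigma$ vanishes above $1/5$. We split
$$
Y=\chi_1Y+Y^\infty+\varsigma_1Y+\upsilon_1Y\varsigma_1\varsigma_2,\qquad
Y^\infty:=\upsilon_1Y(1-\varsigma_1\varsigma_2).
$$
The operator $\varsigma_1Y$ is non-resonant because
$\frac15-\frac12<-\frac18-\frac18$. Clearly
$\upsilon_1Y\varsigma_1\varsigma_2$, $Y'$ and $Y''$ are non-resonant as well.
By Lemma \ref{homological} there are regular
$G^{(r)}=P_2G^{(r)}\in\cO(m_2)$ such that $\mathcal G_r=\widehat{G^{(r)}}$
adds $r$ electrons to the K-shell and
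$$
W^{(1)}=\widehat{\chi_1Y}+\widehat{Y^\infty}+A_1,\qquad W^{(2)}=A_2,\qquad A_r:=[H_0,\mathcal G_r].
$$
By \eqref{eq:smooth} and Lemma \ref{veryfast},
$\Av\sum_i\|\jb{x_i}^{-1}(1-\varsigma_i)\Psi\|^2\prec\lambda^{7/6}$. Hence
Lemma \ref{schur} shows that
\begin{equation}\label{eq:small}
  \Av\left(|(\Psi,\widehat{Y^\infty}\Psi)|+\|\widehat{Y^\infty}\Psi\|^2
  +\|\widehat{Y^\infty}{}^*\Psi\|^2+\|\widehat{\chi_1Y}{}^*\Psi\|^2\right)\prec\lambda^{7/6}.
\end{equation}
Moreover, $\|\mathcal G_r\Psi\|+\|\mathcal G_r^*\Psi\|\lesssim1$ and
$\|[W,\mathcal G_r]\Psi\|+\|[W,\mathcal G_r^*]\Psi\|\prec1$.

\emph{Step 2.} Since $\Av(\Psi,[H,\mathcal G_r]\Psi)=O(\lambda^2)$,
\begin{align*}
\lambda^{-1}\Av(\Psi,A_r\Psi)&=-\Av(\Psi,[W,\mathcal G_r]\Psi)+o(1)\\
&=-\Av(\Psi,[W^{(r)*},\mathcal G_r]\Psi)+o(1).
\end{align*}
In the second step we used Lemma \ref{core}(c). It applies because
$[W,\mathcal G_r]$ is built from $[w_{12},G^{(r)}_{12}]\in\cO(m_2)$ and
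$[w_{13}+w_{23},G^{(r)}_{12}]\in\cO(m_3)$. Next,
$$
2\ri\im[A_r^*,\mathcal G_r]=[H_0,[\mathcal G_r,\mathcal G_r^*]]
=[H,[\mathcal G_r,\mathcal G_r^*]]-\lambda[W,[\mathcal G_r,\mathcal G_r^*]],
$$
and the time-averaged expectation of the right side tends to zero. So the
term $r=2$ in \eqref{eq:current} is $o(1)$. For $r=1$ we find, using
\eqref{eq:small},
\begin{equation}\label{eq:main}
  \lambda^{-1}\im\Av(\Psi,W^{(1)}\Psi)
  =\im\Av\sum_i\left(\lambda^{-1}\chi_i\Psi+\chi_i\mathcal G_1\Psi,\,Y_i\Psi\right)+o(1).
\end{equation}

\emph{Step 3.} Since $\chi_2G^{(1)}=0$, the first entry in this scalar
product is
$$
\lambda^{-1}u_i+G_i\Psi+\chi_iG^{(1)}_i\Psi+\sum_{j,l\ne i}G^{(1)}_{jl}\chi_i\Psi .
$$
The last term contributes $\prec\lambda$ by \eqref{eq:smooth}. The other
three are admissible, and we apply Lemma \ref{amplitudes}. The second term
does not contribute in the limit, since $P_2G=0$. For the third one,
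apply the equation defining $G^{(1)}$ to
$\varphi_\alpha\otimes\varphi_\beta-\varphi_\beta\otimes\varphi_\alpha$. Since
$E_{\alpha\beta}$ is not an eigenvalue of $h$, it shows that
$$
[(\chi_iG_i^{(1)}\Psi)]_{s\alpha\beta}\rightharpoonup\sum_{s'}\varrho_{ss'}
\frac{\chi(h)(1-\chi(h))}{h-E_{\alpha\beta}}F_{s'\alpha\beta}.
$$
This function of $h$ is real and bounded. By spin invariance, the third
term therefore does not contribute to the imaginary part. By Lemma
\ref{wave} and \eqref{eq:flux}, the first term shows that \eqref{eq:main}
tends to $v\Gamma/2$. Inserting this into \eqref{eq:current} proves the
proposition.\qed

\subsection{Proof of Proposition \ref{rate2}}

We have $f\chi=f$ and
$$
f_1S=-f_1Y\sigma_1\sigma_2+S',\qquad S':=f_1\left(Q_2S+P_2SP_1+P_2SQ_1P_2\right).
$$
The function $f$ vanishes below $1/5$, and $\sigma$ vanishes above $1/50$.
Since $\frac15-\frac18>\frac2{50}$ and $\frac15-\frac12>\frac1{50}-\frac12$,
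the operator $S'$ is non-resonant. So $S'=[h_1+h_2,G']$ with a regular
$G'\in\cO(\kappa_{12}^2)$ such that $P_2G'Q_1Q_2=0$. The vectors
$u_i'=f_iu_i-\lambda G_i'\Psi$ satisfy
$\sum_i\|u_i'-f_i\Psi\|^2\prec\lambda^{7/6}$ and
$$
(\ri\partial_t-H)u_i'=\lambda f_i(Y\sigma_1\sigma_2)_i\Psi
-\lambda[W,f_i]u_i-\lambda f_iR_i\Psi+\lambda^2[W,G_i']\Psi .
$$
By Proposition \ref{impulse},
$\lambda\int_0^T\sum_{i\ne l}\|\kappa_{il}u_i'\|^2\dt\prec\lambda^{1/24}$.
Hence, as in \eqref{eq:balance}, the last three terms change
$\sum_i\|u_i'\|^2$ by an amount $\prec\lambda^{1/48}$ during the time $T$.
Since $\sum_i\|u_i'\|^2\to0$ at $t=0$, we obtain
$$
\sum_i\|f_i\Psi_T\|^2=2\tau\im\Av\sum_i\left(\lambda^{-1}f_iu_i',(Y\sigma_1\sigma_2)_i\Psi\right)+o(1).
$$
By Lemma \ref{wave}, Lemma \ref{amplitudes}(b) and $P_2G'Q_1Q_2=0$, we have
$[(\lambda^{-1}f_iu_i')]_{s\alpha\beta}\rightharpoonup f(h)^2U_{s\alpha\beta}$.
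The proposition now follows from Lemma \ref{amplitudes}(a) and
\eqref{eq:flux}.\qed

%%%%%%%%%%%%%%%%%%%%%%

\appendix
\section{The rate is finite and positive}\label{a:gamma}

By the limiting absorption principle \cite{IkebeSaito}, the operator
$\jb x^{-1}(h-E-\ri0)^{-1}\jb x^{-1}$ is bounded uniformly in
$E\in[\frac14,\frac12]$. Since $P_2w_{12}Q_2\in\cO(m_2)$, Lemma
\ref{stability} gives
$$
\Gamma\lesssim\sum_{\alpha<\beta}\|\jb xF_{\uparrow\alpha\beta}\|^2
\lesssim\|\jb{x_1}P_2w_{12}Q_2\Pi_1\Pi_2\|_{\rm HS}^2\lesssim\left(\Tr\jb x^{-2}\Pi\right)^2<\infty .
$$

All $\Gamma_{\alpha\beta}$ are non-negative. We show that
$\Gamma_{\alpha\beta}>0$ when $\alpha$ and $\beta$ are the two $2s$ orbitals.
Up to non-zero constants, the $1s$ and $2s$ functions are $e^{-r}$ and
$(2-r)e^{-r/2}$, and the Coulomb potential of their product is
$(2+3r)e^{-3r/2}$. So $F_{\uparrow\alpha\beta}$ is a non-zero multiple of
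$(4+4r-3r^2)e^{-2r}$. Let $y$ be the solution of $ry''+(2+r/2)y=0$ with
$y(0)=0$ and $y'(0)=1$, so that $y/r$ is the radial generalized
eigenfunction of $h$ with energy $1/4$. Then $\Gamma_{\alpha\beta}$ is a
positive multiple of $(4c_1+4c_2-3c_3)^2$, where
$c_k=\int_0^\infty r^ke^{-2r}y\,\mathrm dr$.

The Laplace transform $\tilde y$ of $y$ satisfies
$(a^2+\frac12)\tilde y'(a)=(2-2a)\tilde y(a)$ for $a>0$. Therefore
$c_0=\tilde y(2)\ne0$, and differentiating the equation at $a=2$ gives
$$
\tfrac92c_{k+1}=(4k+2)c_k-k(k+1)c_{k-1}.
$$
Thus $(c_1,c_2,c_3)=(\frac49,\frac4{27},-\frac{64}{243})c_0$ and
$4c_1+4c_2-3c_3=\frac{256}{81}c_0\ne0$.

\begin{thebibliography}{99}

\bibitem{Auger} P. Auger, \emph{Sur l'effet photo\'electrique compos\'e}, J. Phys. Radium \textbf{6} (1925), 205--208.

\bibitem{BFS} V. Bach, J. Fr\"ohlich and I. M. Sigal, \emph{Spectral analysis for systems of atoms and molecules coupled to the quantized radiation field}, Comm. Math. Phys. \textbf{207} (1999), 249--290.

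\bibitem{Bambynek} W. Bambynek et al., \emph{X-ray fluorescence yields, Auger, and Coster--Kronig transition probabilities}, Rev. Mod. Phys. \textbf{44} (1972), 716--813.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

\bibitem{Davies} E. B. Davies, \emph{Markovian master equations}, Comm. Math. Phys. \textbf{39} (1974), 91--110.

\bibitem{FM} R. L. Frank and K. Merz, \emph{Sharp upper bounds for the density of relativistic atoms: Noninteracting case}, arXiv:2604.04010.

\bibitem{FMS} R. L. Frank, K. Merz and H. Siedentop, \emph{The Scott conjecture for large Coulomb systems: a review}, Lett. Math. Phys. \textbf{113} (2023), 11.

\bibitem{FMSS} R. L. Frank, K. Merz, H. Siedentop and B. Simon, \emph{Proof of the strong Scott conjecture for Chandrasekhar atoms}, Pure Appl. Funct. Anal. \textbf{5} (2020), 1319--1356.

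\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{Hughes} W. Hughes, \emph{An atomic energy lower bound that agrees with Scott's correction}, Adv. Math. \textbf{79} (1990), 213--270.

\bibitem{Hunziker} W. Hunziker, \emph{Resonances, metastable states and exponential decay laws in perturbation theory}, Comm. Math. Phys. \textbf{132} (1990), 177--188.

\bibitem{ILS} A. Iantchenko, E. H. Lieb and H. Siedentop, \emph{Proof of a conjecture about atomic and molecular cores related to Scott's correction}, J. Reine Angew. Math. \textbf{472} (1996), 177--195.

\bibitem{IkebeSaito} T. Ikebe and Y. Sait\=o, \emph{Limiting absorption method and absolute continuity for the Schr\"odinger operator}, J. Math. Kyoto Univ. \textbf{12} (1972), 513--542.

\bibitem{Ivrii} V. Ivrii, \emph{Strong Scott conjecture}, arXiv:1908.05478.

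\bibitem{IS} V. Ivrii and I. M. Sigal, \emph{Asymptotics of the ground state energies of large Coulomb systems}, Ann. of Math. \textbf{138} (1993), 243--335.

\bibitem{Lieb} E. H. Lieb, \emph{Thomas--Fermi and related theories of atoms and molecules}, Rev. Mod. Phys. \textbf{53} (1981), 603--641.

\bibitem{LiebSeiringer} E. H. Lieb and R. Seiringer, \emph{The Stability of Matter in Quantum Mechanics}, Cambridge University Press, 2010.

\bibitem{LS} E. H. Lieb and B. Simon, \emph{The Thomas--Fermi theory of atoms, molecules and solids}, Adv. Math. \textbf{23} (1977), 22--116.

\bibitem{LukkarinenSpohn} J. Lukkarinen and H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. \textbf{183} (2011), 79--188.

\bibitem{Meitner} L. Meitner, \emph{\"Uber die Entstehung der $\beta$-Strahl-Spektren radioaktiver Substanzen}, Z. Phys. \textbf{9} (1922), 131--144.

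\bibitem{MS} K. Merz and H. Siedentop, \emph{Proof of the strong Scott conjecture for heavy atoms: the Furry picture}, arXiv:2007.03895.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{PRSS} M. Porta, S. Rademacher, C. Saffirio and B. Schlein, \emph{Mean field evolution of fermions with Coulomb interaction}, J. Stat. Phys. \textbf{166} (2017), 1345--1364.

\bibitem{Scott} J. M. C. Scott, \emph{The binding energy of the Thomas--Fermi atom}, Phil. Mag. \textbf{43} (1952), 859--867.

\bibitem{SW} H. Siedentop and R. Weikard, \emph{On the leading energy correction for the statistical model of the atom: interacting case}, Comm. Math. Phys. \textbf{112} (1987), 471--490; \emph{On the leading correction of the Thomas--Fermi model: lower bound}, Invent. Math. \textbf{97} (1989), 159--193.

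\bibitem{SigalSoffer} I. M. Sigal and A. Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. \textbf{126} (1987), 35--108.

\bibitem{Simon} B. Simon, \emph{Resonances in $n$-body quantum systems with dilatation analytic potentials and the foundations of time-dependent perturbation theory}, Ann. of Math. \textbf{97} (1973), 247--274.

\bibitem{SofferWeinstein} A. Soffer and M. I. Weinstein, \emph{Time dependent resonance theory}, Geom. Funct. Anal. \textbf{8} (1998), 1086--1128.

\bibitem{SS} J. P. Solovej and W. L. Spitzer, \emph{A new coherent states approach to semiclassics which gives Scott's correction}, Comm. Math. Phys. \textbf{241} (2003), 383--420.

\bibitem{Wentzel} G. Wentzel, \emph{\"Uber strahlungslose Quantenspr\"unge}, Z. Phys. \textbf{43} (1927), 524--530.

\end{thebibliography}

\end{document}
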